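\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\fB{{\mathfrak B}}
\def\fJ{{\mathfrak J}}
\def\fS{{\mathfrak S}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\e{{\mathbf{e}}}
\def\eps{\varepsilon}
\def\rk{\operatorname{rk}}
\def\dist{\operatorname{dist}}
\def\vec#1{\mathbf{#1}}
\def\mand{\qquad\mbox{and}\qquad}

\begin{document}

\title[Points on Klein Hypersurfaces]
{On the Density of Integer Points on Generalised Klein Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Manin--Peyre asymptotic formula for the Klein hypersurface
$$
x_1^{d-1}x_2+x_2^{d-1}x_3+\ldots+x_n^{d-1}x_1=0,
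$$
and for all its nonsingular deformations by diagonal forms, as soon as $n\ge 4d-1$.
The known results need about $d^2$ variables for diagonal forms and exponentially many for general forms.
For $n\le d$, in particular in the Calabi--Yau case $n=d$, we show that every box of side $h$
contains $O(h^{n/2+1+\eps})$ integer points. For even $n$ this exponent is within $1$ of the best possible.
\end{abstract}

\maketitle

\section{Introduction}

For a polynomial $F\in\Z[X_1,\ldots,X_n]$ of degree $d$, let $N_F(\fB)$ be the number of
its integer zeros in a box
\begin{equation}
\label{eq:box}
\fB=[u_1+1,u_1+h]\times\ldots\times[u_n+1,u_n+h],
\end{equation}
where $u_1,\ldots,u_n$ and $h\ge2$ are integers. If $F$ is a nonsingular form and $n$ exceeds a small
multiple of $d$, one expects to save $d$ in the exponent of the trivial bound $h^n$.
For boxes around the origin one also expects an asymptotic formula.

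The proven results require far more variables. A saving of $2-\eps$ is available in general~\cite{BrHB}.
The differencing method of Heath-Brown~\cite{HB1}, as iterated by Marmon~\cite{Mar}, saves more,
but the number of variables that it needs is exponential in the saving. The asymptotic formula is due to
Birch~\cite{Birch} for $n>(d-1)2^d$, and Diao and Wurzinger~\cite{DW} have recently reached
$n\ge2^{d+1}-3$ for the smoothly weighted count. For diagonal forms, the main conjecture in Vinogradov's mean value
theorem~\cite{BDG,Wool} gives the asymptotic formula with about $d^2$ variables, and a saving of
order $n^{1/2}$ when $n=d$. The linear bound of Chow and Dietmann~\cite{CD} in Waring's problem,
see also~\cite{Dav}, works with variables having a special factorisation and does not count all solutions.
Sums of norm forms can be handled with $2d+1$ variables~\cite{BDL}, but they are highly singular.

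Chang and Shparlinski~\cite{CS} looked for special hypersurfaces on which the saving grows
with $n$, and studied the equations
$$
f_1(x_1)+\ldots+f_n(x_n)=ax_1^{k_1}\ldots x_n^{k_n}.
$$
For the Dwork hypersurface, a Calabi--Yau variety with $n=d$, they save about $0.26n^{1/3}$
in counting points with nonzero coordinates.

Here we consider the family in which the variables are coupled along a cycle:
\begin{equation}
\label{eq:cyc}
F(x_1,\ldots,x_n)=\sum_{i=1}^n\bigl(f_i(x_i)+g_i(x_i)x_{i+1}\bigr),\qquad x_{n+1}=x_1,
\end{equation}
where $f_i,g_i\in\Z[X]$. Its best known member is the {\it Klein form\/}
\begin{equation}
\label{eq:Klein}
x_1^{d-1}x_2+x_2^{d-1}x_3+\ldots+x_n^{d-1}x_1,
\end{equation}
which is nonsingular for $d\ge3$. A nonsingular form must contain, for every $i$, some monomial
$x_i^{d-1}x_j$. The choices $j=i$ and $j=i+1$ give the Fermat and Klein forms.
We show that for the family~\eqref{eq:cyc} a number of variables linear in $d$ is enough.

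\begin{thm}
\label{thm:Asymp}
Let $d\ge3$ and $n\ge4d-1$, and let
$$
F=\sum_{i=1}^n\left(a_ix_i^{d-1}x_{i+1}+b_ix_i^d\right)
$$
with integers $a_i\ne0$ and $b_i$. Let $\cR\subseteq[-1,1]^n$ be a product of intervals of positive length,
let $m\ge1$ be an integer and let $\vec r\in\Z^n$. Then for $B\ge1$ the number of integer zeros
$\vec x\in B\cR$ of $F$ with $\vec x\equiv\vec r\pmod m$ is
$$
\fS\fJ B^{n-d}+O\left(B^{n-d-1/(20d)}\right),
$$
where the singular series $\fS$ and the singular integral $\fJ$, given by~\eqref{eq:SJ}, converge absolutely.
We have $\fS\fJ>0$ if $F$ has a nonsingular zero in the interior of $\cR$ and, for every prime $p$,
a nonsingular zero in $\vec r+m\Z_p^n$.
\end{thm}

Thus every nonsingular hypersurface of this shape satisfies the Hasse principle and weak approximation.
By M\"obius inversion it also satisfies the Manin--Peyre conjecture~\cite{Pey}, with no points removed.
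The form~\eqref{eq:Klein} vanishes at $(1,0,\ldots,0)$, so its leading constant is positive and its rational
zeros are Zariski dense. We know of no earlier family of nonsingular hypersurfaces over $\Q$, of unbounded
degree, for which the asymptotic formula has been established with $n=O(d)$.

The corresponding upper bound holds for all equations~\eqref{eq:cyc} and all boxes.

\begin{thm}
\label{thm:Many}
Let $d\ge3$ and $n\ge4d-2$. Let $F$ be given by~\eqref{eq:cyc}, where $g_1,\ldots,g_n$ are of degree $d-1$
and $f_1,\ldots,f_n$ are arbitrary. Then for every box~\eqref{eq:box} we have
$$
N_F(\fB)\ll h^{n-d+\eps}.
$$
\end{thm}

With few variables we obtain almost the square root of the trivial bound.

\begin{thm}
\label{thm:Few}
Let $d\ge3$ and $2\le n\le d$, and let $F$ be given by~\eqref{eq:cyc} with $f_i$ and $g_i$ as in Theorem~\ref{thm:Many}.
Then for every box~\eqref{eq:box} we have
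$$
N_F(\fB)\ll h^{n/2+1+\eps}.
$$
\end{thm}

For the Calabi--Yau Klein hypersurface this is a saving of $n/2-1-\eps$. For even $n$ no saving greater than
$n/2$ is possible, as~\eqref{eq:Klein} vanishes when $x_2=x_4=\ldots=x_n=0$.

The notations $U\ll V$ and $U=O(V)$ both mean $|U|\le cV$, and $\eps$ is an arbitrarily small positive
number, which may change from line to line. In Theorem~\ref{thm:Asymp} and its proof the constant $c$ may
depend on $F$, $\cR$, $m$ and $\eps$. Elsewhere it depends only on $\eps$ and on degrees, ranks and numbers of variables.
In particular, in Theorems~\ref{thm:Many} and~\ref{thm:Few} it depends only on $d$, $n$ and $\eps$.

The proofs use no differencing. The exponential sum attached to~\eqref{eq:cyc} is the trace of a product
of $n$ matrices, and the large sieve controls their singular values by the clustering of $\alpha g_i(x)$
modulo $1$ at scale $1/h$. Moments of these clusters count linear relations, with coefficients up to $h$,
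between values of $g_i$. Correlations of $\alpha x^k$ modulo $1$ have been studied in~\cite{LRT} for $k$ much larger
than their order, whereas we need sharp upper bounds for orders proportional to $k$.
We obtain these in Section~\ref{sec:rel} by adding one value at a time and following the canonical
filtration of the lattice of relations. The arithmetic input at each step is proved in Section~\ref{sec:val}.

\section{Some Classical Results on Lattices and Matrices}

Lattices lie in Euclidean space and need not have full rank. We write $\rk\Gamma$ and $\det\Gamma$ for the
rank and determinant of $\Gamma$, with $\det\{0\}=1$, and $\R\Gamma$ for its real span.
For the three parts of the next lemma see~\cite[Section~3.5]{TV}, \cite[Lemma~3.36]{TV} and~\cite[Section~1]{Gra}.

\begin{lem}
\label{lem:Latt}
Let $\Gamma$ be a lattice of rank $r$ with successive minima $\lambda_1\le\ldots\le\lambda_r$.
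\begin{itemize}
\item[(i)] We have $\det\Gamma\le\lambda_1\ldots\lambda_r\ll\det\Gamma$, and $\Gamma$ has
$O\left(\prod_i(1+Z/\lambda_i)\right)$ points of length at most $Z$.
\item[(ii)] For a symmetric convex body $\cC\subseteq\R\Gamma$ there are $\gamma_1,\ldots,\gamma_r\in\Gamma$
and $N_1,\ldots,N_r\ge1$ with $N_1\ldots N_r\ll\#(\Gamma\cap\cC)$, such that every point of $\Gamma\cap\cC$
equals $\sum_iz_i\gamma_i$ with integers $|z_i|\le N_i$.
\item[(iii)] For sublattices $M,M'\subseteq\Gamma$ we have
$$
\det(M\cap M')\det(M+M')\le\det M\det M'.
$$
\end{itemize}
\end{lem}

Put $\e(z)=\exp(2\pi iz)$, and let $\|z\|$ be the distance from $z$ to the nearest integer.
We use the large sieve in the following form, see~\cite[Theorem~7.7]{IwKow}.

\begin{lem}
\label{lem:LS}
If $\|\theta_i-\theta_j\|\ge1/h$ for $i\ne j$, then the matrix $(\e(\theta_iy))$, with columns $y=1,\ldots,h$,
has operator norm at most $(2h)^{1/2}$.
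\end{lem}

Let $\|A\|_n$ be the $\ell^n$ norm of the sequence of singular values of a matrix $A$.
For the next lemma see~\cite[Chapter~2]{Sim}.

\begin{lem}
\label{lem:Sch}
The function $\|\cdot\|_n$ is a norm, and it does not increase on multiplication by a matrix of operator norm at most $1$.
For square matrices $A_1,\ldots,A_n$ of the same size we have
$$
|\operatorname{Tr}(A_1\ldots A_n)|\le\|A_1\|_n\ldots\|A_n\|_n.
$$
\end{lem}

\section{Polynomial Values and Lattice Points}
\label{sec:val}

In this section we use a variant of the determinant method of Bombieri and Pila~\cite{BP}, in the $p$-adic form
introduced by Heath-Brown~\cite{HB2}. We work with one fixed prime and with spaces of functions on finite sets,
so no auxiliary varieties appear.

Fix a prime $p$, an integer $D\ge1$, a nonempty finite set $\cS\subseteq\Z$ and a $\Q$-vector space $\cV$ of functions
$\cS\to\Q$ with $\dim\cV\le D$. A {\it $0$-tree\/} is a one-point subset of $\cS$.
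A {\it $(b+1)$-tree\/} is a nonempty union $\cT$ of $b$-trees $\cT_1,\cT_2,\ldots$ with two properties:
\begin{itemize}
\item for some $t\ge0$, the set $\cT$ lies in one residue class modulo $p^t$, each $\cT_i$ lies in one class
modulo $p^{t+1}$, and these classes are distinct;
\item if $u\in\cV$ and $u|_\cT\ne0$, then $u|_{\cT_i}\ne0$ for more than $D$ indices $i$.
\end{itemize}

\begin{lem}
\label{lem:Tree}
If $\cS\subseteq[1,p^L]$, then $\cS$ contains a $b$-tree for some $b\ge0$ with $\#\cS\le p^b(D^2+1)^L$.
\end{lem}

\begin{proof}
Let $b\ge-1$ and $0\le l\le L$. It is enough to show that a set $\cS'\subseteq\cS$, which lies in one class modulo
$p^{L-l}$ and contains no $(b+1)$-tree, has at most $p^b(D^2+1)^l$ elements.
This is clear if $b=-1$ or $l=0$. Otherwise we split $\cS'$ into $p$ classes modulo $p^{L-l+1}$.

Suppose that more than $D^2$ of these contain a $b$-tree, and choose one tree in each.
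As long as some $u\in\cV$ has nonzero restriction to at least one but at most $D$ of the chosen trees,
we discard those trees. Each such step lowers the dimension of the restriction of $\cV$ to the union.
So at most $D^2$ trees are discarded, and the rest form a $(b+1)$-tree, which is impossible.

Hence at most $D^2$ classes contain a $b$-tree, and induction on $l$ gives
$$
\#\cS'\le\left(D^2p^b+p\cdot p^{b-1}\right)(D^2+1)^{l-1}=p^b(D^2+1)^l,
$$
as required.
\end{proof}

Now fix an integer $J\ge1$. For a $\Q$-vector space $\cL$ of functions $\cT\to\Q$ on a set $\cT\subseteq\cS$, put
$$
\cL_j=\{u:\ u,xu,\ldots,x^ju\in\cL\}\mand W(\cL)=\sum_{j=1}^J\dim\cL_j .
$$
Given a basis $u_1,\ldots,u_s$ of $\cL$, consider the nonzero determinants $\det(u_i(y_l))$ with
$y_1,\ldots,y_s\in\cT$. Let $\Delta(\cL)$ be the difference between the largest and the smallest of their
$p$-adic orders, with $\Delta(\{0\})=0$. It does not depend on the basis.

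\begin{lem}
\label{lem:Spread}
If $\cT$ is a $b$-tree and $\cL$ is a subspace of $\cV|_\cT$ of dimension $s$, then
$$
\Delta(\cL)\ge(b-s)W(\cL).
$$
\end{lem}

\begin{proof}
We use induction on $b+s$, and may assume that $b>s\ge1$. Choose $y_1,\ldots,y_s$ giving a determinant of the
smallest order. Since $s\le D$, one of the $(b-1)$-trees forming $\cT$, say $\cT_1$, contains none of these points and
satisfies $\cQ=\cL|_{\cT_1}\ne0$. Let $\cK$ be the kernel of the restriction $\cL\to\cQ$.
We have $\cK_j=\cK\cap\cL_j$ and $\cL_j|_{\cT_1}\subseteq\cQ_j$, so
\begin{equation}
\label{eq:W}
W(\cK)+W(\cQ)\ge W(\cL).
\end{equation}

Suppose that $\cK\ne0$, and extend a basis of $\cK$ to a basis of $\cL$. The product of a determinant for $\cK$ and
a determinant for $\cQ$ is then a block triangular determinant for $\cL$.
Hence $\Delta(\cL)\ge\Delta(\cK)+\Delta(\cQ)$. Both spaces have dimension at most $s-1$, so the result
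follows from the induction hypothesis and~\eqref{eq:W}.

Suppose that $\cK=0$. Let $\Omega$ be the free $\Z_{(p)}$-module of those $u\in\cL$ which are $p$-integral at
$y_1,\ldots,y_s$. By Cramer's rule and the choice of these points, all $u\in\Omega$ are $p$-integral on $\cT$.
For any basis of $\Omega$, the smallest order of a determinant is therefore $0$.

Take $x_0\in\cT_1$ and put $\xi(x)=(x-x_0)/p^t$, with $t$ as in the definition of $\cT$.
This function is integral on $\cT$, divisible by $p$ on $\cT_1$ and prime to $p$ at each $y_l$. We have
$$
\cL\supseteq\xi\cL_1\supseteq\ldots\supseteq\xi^J\cL_J\mand\dim\xi^j\cL_j=\dim\cL_j .
$$
If $u\in\cL_j$ and $\xi^ju\in\Omega$, then $u\in\Omega$, so $\xi^ju$ is divisible by $p^j$ on $\cT_1$.
Choose a basis of $\Omega$ adapted to this chain of subspaces. Then every determinant formed with points of $\cT_1$
is divisible by $p^{W(\cL)}$. Therefore
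$$
\Delta(\cL)\ge W(\cL)+\Delta(\cQ)\ge W(\cL)+(b-1-s)W(\cQ),
$$
and~\eqref{eq:W} completes the proof.
\end{proof}

We deduce the estimate that is needed later. For polynomial values in an ordinary arithmetic progression,
a bound of this type is due to Bourgain and Demeter~\cite{BD}.

\begin{lem}
\label{lem:Values}
Let $g\in\Q[X]$ be of degree $k\ge1$. Let $\Gamma$ be a lattice of rank $r$, let $\cC\subseteq\R\Gamma$ be a symmetric convex
body, and let $\ell_0,\ell_1:\Gamma\to\Q$ be homomorphisms. Then the number of integers $x\in[1,h]$ such that
$$
\ell_0(\gamma)\ne0\mand g(x)=\ell_1(\gamma)/\ell_0(\gamma)
$$
for some $\gamma\in\Gamma\cap\cC$ is $O\left(h^\eps(\#(\Gamma\cap\cC))^{1/k}\right)$, where the implied constant depends
only on $k$, $r$ and $\eps$.
\end{lem}

\begin{proof}
Let $\cS$ be the set of these $x$, which we assume to be nonempty. Choosing one $\gamma$ for each $x$ and using
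Lemma~\ref{lem:Latt}(ii), we get functions $z_i:\cS\to\Z$ with $|z_i|\le N_i$. We regard $\ell_0,\ell_1$ as
linear forms in $z_1,\ldots,z_r$.

Fix a large integer $E$. For $0\le e\le E$ let $\cV^{(e)}$ be spanned by the monomials
\begin{equation}
\label{eq:mon}
x^az_1^{c_1}\ldots z_r^{c_r},\qquad0\le a<k,\quad c_1+\ldots+c_r=e,
\end{equation}
which we say are of level $e$. Let $D$ be the number of monomials of level $E$, and let $p$ be the least prime
exceeding $(D^2+1)^E$. Lemma~\ref{lem:Tree} with $\cV=\cV^{(E)}$ gives a $b$-tree $\cT$ with
\begin{equation}
\label{eq:Sb}
\#\cS\ll p^bh^{1/E}.
\end{equation}
We may assume that $b\ge D$. Put $\cL=\cV|_\cT$, $J=kE$,
$$
H(e)=\dim\cV^{(e)}|_\cT\mand A=H(0)+\ldots+H(E-1)\ge1 .
$$

Let $1\le i\le E$. A polynomial of degree less than $k(i+1)$ is a linear combination of the $x^ag^l$ with $a<k$ and $l\le i$,
and on $\cS$ we have $\ell_0^ig^l=\ell_0^{i-l}\ell_1^l$. Hence $\ell_0^i\cV^{(E-i)}|_\cT\subseteq\cL_j$ for $j\le ki$.
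As $\ell_0$ has no zeros on $\cT$, this gives $W(\cL)\ge kA$.

Order the monomials~\eqref{eq:mon} lexicographically by $(c_1,\ldots,c_r,a)$. Call a monomial {\it standard\/} if on $\cT$ it is not a linear
combination of earlier monomials of the same level. The standard monomials of level $e$ form a basis of $\cV^{(e)}|_\cT$.
If a standard monomial is divisible by $z_i$, then the quotient is standard.
So at most $H(E-j)$ standard monomials of level $E$ have $c_i\ge j$, and the sum of $c_i$ over the standard
monomials of level $E$ is at most $A$. Summing over $i$ we also obtain $EH(E)\le rA$.

For this basis of $\cL$ all determinants are integers. By Lemma~\ref{lem:Spread}, one of them is nonzero and
divisible by $p^{(b-D)kA}$. Thus
$$
p^{(b-D)kA}\le D!\,h^{kH(E)}(N_1\ldots N_r)^A,
$$
which yields $p^b\ll h^{r/E}(N_1\ldots N_r)^{1/k}$. It remains to use~\eqref{eq:Sb} and to take $E\ge(r+1)/\eps$.
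\end{proof}

\section{Linear Relations between Polynomial Values}
\label{sec:rel}

Let $g\in\Z[X]$ be of degree $k\ge2$. We denote by $T_s$ the number of integer solutions to
\begin{equation}
\label{eq:rel}
\sum_{i=1}^sz_i\left(g(x_i)-g(x_0)\right)=0,\qquad1\le x_0,\ldots,x_s\le h,\quad|z_i|\le h .
\end{equation}
Our aim is to bound $T_s$ optimally for $s\le k/2$ and for $s=2k$.

We use the canonical filtration of Stuhler~\cite{Stu} and Grayson~\cite{Gra}, and recall what we need of it.
For a lattice $M\subseteq\Z^s$ and $\nu>0$ put
$$
V(M)=\frac{\log\det M}{\log h}\ge0\mand\phi_\nu(M)=\nu\rk M-V(M).
$$
By Lemma~\ref{lem:Latt}(iii),
$$
\phi_\nu(M+M')+\phi_\nu(M\cap M')\ge\phi_\nu(M)+\phi_\nu(M').
$$
Hence, among the sublattices of a lattice $\Lambda\subseteq\Z^s$ that maximise $\phi_\nu$, there is a largest one,
$M(\Lambda,\nu)$. It is primitive in $\Lambda$, and the same inequality shows that it increases with $\Lambda$.
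It has the least determinant among the sublattices of its rank. Therefore, as $\nu$ varies, at most one lattice of each rank occurs.

Given $\vec x=(x_0,\ldots,x_s)$, put $v_i=g(x_i)-g(x_0)$, and for $0\le t\le s$ let
$$
\Lambda_t=\{\vec z\in\Z^t:\ z_1v_1+\ldots+z_tv_t=0\}.
$$
Here $\Z^{t-1}\subseteq\Z^t$ in the usual way. We write
\begin{gather*}
M_t(\nu)=M(\Lambda_t,\nu),\qquad c_t(\nu)=\rk M_t(\nu),\qquad V_t(\nu)=V(M_t(\nu)),\\
R_t(\nu)=\nu c_t(\nu)-V_t(\nu),\qquad G_t=R_t-R_{t-1},\qquad j_t=c_t-c_{t-1}.
\end{gather*}
The function $R_t$ is nonnegative, continuous and piecewise linear, it tends to $0$ as $\nu\to0$, and $R_t'=c_t$
outside a finite set.

If $M_t(\nu)\subseteq\Z^{t-1}$, then $M_t(\nu)=M_{t-1}(\nu)$ and $j_t(\nu)=G_t(\nu)=0$.
Otherwise $j_t(\nu)\ge1$, and intersecting $M_t(\nu)$ with $\Z^{t-1}$ lowers the rank by one without increasing the determinant.
In both cases
\begin{equation}
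\label{eq:G}
0\le G_t(\nu)\le\nu .
\end{equation}
Finally, independent vectors realising the first $c$ minima of $\Lambda_s$ generate a lattice of determinant at most
$\lambda_1\ldots\lambda_c$. So Lemma~\ref{lem:Latt}(i) gives
\begin{equation}
\label{eq:TR}
T_s\ll\sum_{\vec x}h^{R_s(1)}.
\end{equation}

The next lemma says that a value of $x_t$ which creates new short relations is rare.
One may think of $h^{\eta_t}$ as the number of choices for $x_t$.

\begin{lem}
\label{lem:Step}
There are real numbers $\eta_t=\eta_t(x_0,\ldots,x_t)\le1$, $t=1,\ldots,s$, such that
\begin{equation}
\label{eq:sum eta}
\sum_{\vec x}h^{-\eta_1-\ldots-\eta_s}\ll h^{1+\eps},
\end{equation}
and such that for every $\nu>0$ with $j_t(\nu)\ge1$ we have
\begin{equation}
\label{eq:step}
k\eta_t\le V_{t-1}(\nu)+\left(t-c_{t-1}(\nu)\right)\left(\nu-\frac{G_t(\nu)}{j_t(\nu)}\right).
\end{equation}
\end{lem}

\begin{proof}
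Let $E_t$ be the minimum of
\begin{equation}
\label{eq:Et}
\det M\cdot\dist(\vec w,\R M)^{t-\rk M}
\end{equation}
over the lattices $M=M_{t-1}(\nu)$, $\nu>0$, and the vectors $\vec w\in\Lambda_t$ with $w_t\ne0$.
If there is no such vector we put $E_t=\infty$. The distance in~\eqref{eq:Et} is at least $1$, so $E_t\ge1$.
Define $\eta_t$ by
$$
h^{k\eta_t}=\min\{h^k,E_t/C\},
$$
where $C$ is a sufficiently large constant depending only on $s$.

Fix $x_0,\ldots,x_{t-1}$ and one of the at most $t$ lattices $M$. We count the $x_t$ for which~\eqref{eq:Et} is at most $Z$
for some $\vec w$. Put $r=t-\rk M$ and $N=(Z/\det M)^{1/r}$; we may assume that $N\ge1$.
Let $\Gamma\cong\Z^t/M$ be the projection of $\Z^t$ to the orthogonal complement of $M$.
It has determinant $1/\det M$ and is generated by vectors of length at most $1$. By Lemma~\ref{lem:Latt}(i)
it has $O(N^r\det M)=O(Z)$ points of length at most $N$. The linear forms
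$$
\ell_0(\vec w)=w_t\mand\ell_1(\vec w)=g(x_0)w_t-\sum_{i<t}v_iw_i
$$
vanish on $M$, so they are defined on $\Gamma$, and $\vec w\in\Lambda_t$ means that $\ell_1(\vec w)=g(x_t)\ell_0(\vec w)$.
By Lemma~\ref{lem:Values}, there are thus $O(h^\eps Z^{1/k})$ values of $x_t$ with $E_t\le Z$.
A dyadic decomposition gives $\sum_{x_t}h^{-\eta_t}\ll h^\eps$. Summing in turn over $x_s,\ldots,x_0$ we get~\eqref{eq:sum eta}.

Now suppose that $j=j_t(\nu)\ge1$, and put $G=G_t(\nu)$ and $M=M_{t-1}(\nu)$. The projection of $M_t(\nu)$ to the orthogonal
complement of $M$ has rank $j$ and determinant $h^{j\nu-G}$. Let $\vec w_1,\ldots,\vec w_j\in M_t(\nu)$ project to independent
vectors realising its minima $\lambda_1,\ldots,\lambda_j$. At least one of them, say $\vec w_i$, is outside $\Z^{t-1}$, and we take the
least such $i$. If $i=1$, then $\lambda_i\ll h^{\nu-G/j}$. If $i>1$, then $\vec w_1\in\Lambda_{t-1}$, and the inequality
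$\phi_\nu(M+\Z\vec w_1)\le\phi_\nu(M)$ shows that $\lambda_1\ge h^\nu$. Hence again
$$
\lambda_i\ll h^{j\nu-G}h^{-(j-1)\nu}\le h^{\nu-G/j}.
$$
Taking $\vec w=\vec w_i$ in~\eqref{eq:Et} we obtain~\eqref{eq:step}.
\end{proof}

For small $s$ we average~\eqref{eq:step} over the scales $\nu$.

\begin{lem}
\label{lem:Small}
For $1\le s\le k/2$ we have $T_s\ll h^{s+1+\eps}$.
\end{lem}

\begin{proof}
Put $\Psi_0=0$, and for $1\le t\le s$ put
$$
\Psi_t=\frac{2t}k\int_0^1R_t(ak/t)\,da
=2\int_0^1\max_{M\subseteq\Lambda_t}\left(a\rk M-\frac tkV(M)\right)da .
$$
We claim that
\begin{equation}
\label{eq:Psi}
\Psi_t-\Psi_{t-1}\le1-\eta_t .
\end{equation}
Let $A=k/t$, so that $\Psi_t=2A^{-2}\int_0^AR_t\,d\nu$. Taking $M=M_{t-1}(aA)$ in the formula for $\Psi_{t-1}$, we find that
\begin{equation}
\label{eq:Psi diff}
\Psi_t-\Psi_{t-1}\le\frac2{A^2}\int_0^AG_t\,d\nu-\frac2{kA}\int_0^AV_{t-1}\,d\nu .
\end{equation}

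Since $R_{t-1}\ge0$, we have $c_{t-1}\ge V_{t-1}/\nu$. If $j_t\ge1$, this and~\eqref{eq:G} give
$$
c_{t-1}\left(\nu-G_t/j_t\right)\ge V_{t-1}-V_{t-1}/j_t .
$$
So~\eqref{eq:step} implies that
$$
tG_t\le(t\nu-k\eta_t)j_t+V_{t-1}.
$$
This also holds if $j_t=0$. We integrate over $0<\nu\le A$, using $j_t=G_t'$ and integration by parts, and obtain
$$
2t\int_0^AG_t\,d\nu\le k(1-\eta_t)G_t(A)+\int_0^AV_{t-1}\,d\nu .
$$
Divide by $tA^2=kA$ and recall that $G_t(A)\le A$ and $\eta_t\le1$. Together with~\eqref{eq:Psi diff}, this proves~\eqref{eq:Psi}.

Taking $M=M_s(1)$ in the formula for $\Psi_s$, we now get
$$
R_s(1)\le c_s(1)-\frac{2s}kV_s(1)\le\Psi_s\le s-\eta_1-\ldots-\eta_s .
$$
The result follows from~\eqref{eq:TR} and~\eqref{eq:sum eta}.
\end{proof}

For $s=2k$ one scale is enough.

\begin{lem}
\label{lem:Large}
We have $T_{2k}\ll h^{3k+\eps}$.
\end{lem}

\begin{proof}
Let $s=2k$. We may assume that the coefficients of $g$ are of size $h^{O(1)}$. Indeed, each solution to~\eqref{eq:rel} imposes a
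linear equation, with integer coefficients $O(h^{k+1})$, on the coefficients of $g$. By Cramer's rule the common solutions of these
equations are spanned by integer vectors of size $h^{O(1)}$. One of these vectors gives a polynomial of degree $k$,
and replacing $g$ by it does not decrease $T_s$.

We take $\nu=1$ and omit it from the notation. Put
$$
\rho_t=t-c_t\mand\Phi_t=t-R_t=V_t+\rho_t .
$$
We split the sum~\eqref{eq:TR} into three parts according to the value of $\rho_s$.

If $\rho_s=0$, then $v_1=\ldots=v_s=0$. There are $O(h)$ such $\vec x$, and they contribute $O(h^{2k+1})$.

If $\rho_s=1$, then $\vec v=(v_1,\ldots,v_s)\ne0$ and $M_s=\Lambda_s$. This lattice has determinant $|\vec v|/q$,
where $q=\gcd(v_1,\ldots,v_s)$. By symmetry we may assume that $v_1\ne0$. There are $O(h^{2+\eps})$ choices for $x_0$, $x_1$,
the divisor $q$ of $v_1$, and a power of two $Z$ with $Z\le|\vec v|/q<2Z$.
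For $i\ge2$ we have $g(x_i)=g(x_0)+qy$ with an integer $|y|\le2Z$. By Lemma~\ref{lem:Values} with $\Gamma=\Z^2$ and
$\cC=[-1,1]\times[-2Z,2Z]$, this leaves $O(h^\eps\min\{h,Z^{1/k}\})$ values of $x_i$. So the contribution is
$$
\ll h^{2+\eps}\max_{Z\ge1}\left(\min\{h,Z^{1/k}\}^{2k-1}\,\frac{h^{2k-1}}Z\right)\le h^{3k+\eps}.
$$

It remains to treat $\rho_s\ge2$. For $I\subseteq\{1,\ldots,s\}$ let $\Lambda_I$ consist of the vectors of $\Lambda_s$ supported on $I$.
Choose a maximal $I$ with $M(\Lambda_I,1)=\{0\}$. Permuting $x_1,\ldots,x_s$ changes neither $R_s$ nor $\rho_s$, so at the
cost of a factor $s!$ we may assume that $I=\{1,\ldots,t_0\}$. Then $\rho_{t_0}=\Phi_{t_0}=t_0$.
For $t>t_0$ the lattice $M(\Lambda_{I\cup\{t\}},1)$ is nonzero, hence not supported on $I$, and it is contained in $M_t$.
Thus $j_t\ge1$. Since
$$
\rho_{t-1}-\rho_t=j_t-1\mand\Phi_t-\Phi_{t-1}=1-G_t\ge0,
$$
we have $\rho_t\ge2$ and $\Phi_t\le\Phi_s$ for $t\ge t_0$.

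Put $\beta=k+1-\Phi_s$. We claim that
\begin{equation}
\label{eq:beta}
\sum_{t=1}^s(1-\eta_t)\ge\beta .
\end{equation}
We may assume that $\beta>0$, and then $t_0\le k$. Let $t>t_0$. As $t-c_{t-1}=\rho_t+j_t$ and $V_t=V_{t-1}+j_t-G_t$,
the inequality~\eqref{eq:step} reads
$$
k\eta_t\le\Phi_t-\rho_tG_t/j_t .
$$
For an integer $j\ge1$ and $0\le G\le1$ we have $2G/j\ge3-j-2(1-G)$. Hence
$$
k(1-\eta_t)\ge\beta+1-(\rho_{t-1}-\rho_t)-2(\Phi_t-\Phi_{t-1}).
$$
Summing over $t_0<t\le2k$, we obtain
$$
k\sum_{t>t_0}(1-\eta_t)\ge(2k-t_0)\beta+2k+\rho_s-2\Phi_s\ge(k+2)\beta,
$$
which proves~\eqref{eq:beta}. Therefore
$$
R_s=k-1+\beta\le3k-1-\eta_1-\ldots-\eta_s,
$$
and by~\eqref{eq:sum eta} this case also contributes $O(h^{3k+\eps})$.
\end{proof}

\section{Exponential Sums along a Cycle}

For $g\in\Z[X]$ of degree $k\ge2$, a real $\alpha$ and an integer $x\in[1,h]$, let $\mu_g(\alpha,x)$ be the number of
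integers $y\in[1,h]$ with
$$
\|\alpha(g(y)-g(x))\|\le1/h .
$$
For real $\sigma\ge0$ we put
$$
U_\sigma(g;\alpha)=\frac1h\sum_{x=1}^h\left(\frac{\mu_g(\alpha,x)}h\right)^\sigma .
$$

\begin{lem}
\label{lem:Trace}
Let $n\ge2$, and let $\omega_1,\ldots,\omega_n$ be complex functions with $|\omega_i|\le1$. Then
$$
\sum_{x_1,\ldots,x_n=1}^h\ \prod_{i=1}^n\omega_i(x_i)\,\e\left(\alpha g_i(x_i)x_{i+1}\right)
\ll h^{n+\eps}\sum_{i=1}^nU_{n/2-1}(g_i;\alpha).
$$
\end{lem}

\begin{proof}
The sum is the trace of the product of the $h\times h$ matrices with entries $\omega_i(x)\e(\alpha g_i(x)y)$.
By Lemma~\ref{lem:Sch} it is enough to show that the matrix $K=(\e(\alpha g(x)y))_{x,y}$ satisfies
\begin{equation}
\label{eq:K}
\|K\|_n^n\ll h^{n+\eps}U_{n/2-1}(g;\alpha).
\end{equation}
For a power of two $Y\le h$, let $K_Y$ be obtained from $K$ by keeping the rows with $Y\le\mu_g(\alpha,x)<2Y$
and replacing the others by zero. Let $X$ be the number of rows kept. A greedy colouring divides them into at most $2Y$ classes,
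in each of which the points $\alpha g(x)$ are $1/h$-separated modulo $1$. By Lemma~\ref{lem:LS} the squares of the singular values
of $K_Y$ are at most $4hY$, and their sum is $hX$. Hence
$$
\|K_Y\|_n^n\le(4hY)^{n/2-1}hX\ll h^nU_{n/2-1}(g;\alpha).
$$
The triangle inequality over the $O(\log h)$ values of $Y$ gives~\eqref{eq:K}.
\end{proof}

\begin{lem}
\label{lem:Mean}
For integers $0\le s\le k/2$ we have
$$
\int_0^1U_s(g;\alpha)\,d\alpha\ll h^{-s+\eps},
$$
and furthermore
$$
\int_0^1U_{2k}(g;\alpha)\,d\alpha\ll h^{-k-1+\eps}.
$$
\end{lem}

\begin{proof}
The case $s=0$ is trivial. Put $H=\lfloor h/2\rfloor$. The Fej\'er kernel
$$
\sum_{|z|<H}\left(1-|z|/H\right)\e(z\theta)
$$
is nonnegative, and it is $\gg h$ for $\|\theta\|\le1/h$. Using it to majorise each of the $s$ factors $\mu_g(\alpha,x)$, we get
by orthogonality
$$
\int_0^1U_s(g;\alpha)\,d\alpha\ll h^{-2s-1}T_s
$$
for every integer $s\ge1$. Now we apply Lemmas~\ref{lem:Small} and~\ref{lem:Large}.
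\end{proof}

For the asymptotic formula we also need a pointwise bound. Put
$$
Z(\alpha)=\min_{q\ge1}\max\left\{q,\ h^{k+1}\|q\alpha\|\right\}.
$$

\begin{lem}
\label{lem:Point}
If $|g(x)|\le Ch^k$ for $1\le x\le h$, where $C\ge1$, then
$$
\mu_g(\alpha,x)\ll h^{1+\eps}\min\{h,Z(\alpha)\}^{-1/k},
$$
where the implied constant may also depend on $C$.
\end{lem}

\begin{proof}
Let $Y=2Ch^k$. The lattice of the points $(v/Y,h(\alpha v-u))$, with $u,v\in\Z$, has determinant $h/Y$ and first minimum
$\gg\min\{h,Z(\alpha)/h^k\}$. By Lemma~\ref{lem:Latt}(i), the body
$$
\cC=\{(t,u,v):\ |t|\le1,\ |v|\le Y,\ |\alpha v-u|\le1/h\}
$$
contains $O(h^k/\min\{h,Z(\alpha)\})$ points of $\Z^3$. We apply Lemma~\ref{lem:Values} with $\ell_0=t$ and $\ell_1=g(x)t+v$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Asymp}}

Put $k=d-1$ and $\sigma=n/2-1$, so that $\sigma\ge2k+1/2$. The number of zeros to be counted is $\int_0^1S(\alpha)\,d\alpha$, where
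$$
S(\alpha)=\sum_{\substack{\vec x\in B\cR\cap\Z^n\\ \vec x\equiv\vec r\ (\mathrm{mod}\ m)}}\e(\alpha F(\vec x)).
$$
Let $h=2\lceil B\rceil+1$ and translate each variable by $\lceil B\rceil+1$. Then $S(\alpha)$ becomes a sum as in
Lemma~\ref{lem:Trace} with $g_i(X)=a_i(X-\lceil B\rceil-1)^k$. The interval and congruence conditions, and all terms which involve
only one variable, go into the weights $\omega_i$. Lemmas~\ref{lem:Trace} and~\ref{lem:Point} give
\begin{equation}
\label{eq:S1}
S(\alpha)\ll B^{n+\eps}\min\{B,Z(\alpha)\}^{-1/(2k)}\sum_{i=1}^nU_{2k}(g_i;\alpha),
\end{equation}
and also
\begin{equation}
\label{eq:S2}
S(\alpha)\ll B^{n+\eps}\min\{B,Z(\alpha)\}^{-\kappa},\qquad\kappa=2+\frac1{2k}.
\end{equation}

For coprime $a$ and $q\ge1$, let $S_{a,q}$ be the mean value of $\e(aF(\vec x)/q)$ over the classes $\vec x$ modulo $qm$ with
$\vec x\equiv\vec r\pmod m$. Let
$$
I(\gamma)=\int_\cR\e(\gamma F(\vec y))\,d\vec y,
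$$
and define
\begin{equation}
\label{eq:SJ}
\fS=m^{-n}\sum_{q=1}^\infty\sum_{\substack{a=1\\ \gcd(a,q)=1}}^qS_{a,q}\mand\fJ=\int_{-\infty}^\infty I(\gamma)\,d\gamma .
\end{equation}
Write $\alpha=a/q+\gamma B^{-d}$ and $P=q(1+|\gamma|)$. Splitting into classes modulo $qm$ and replacing sums by integrals, we get for $P\le B$
\begin{equation}
\label{eq:Major}
S(\alpha)=m^{-n}S_{a,q}I(\gamma)B^n+O\left(PB^{n-1}\right).
\end{equation}

As in~\cite{Birch}, we bound $S_{a,q}$ and $I(\gamma)$ by making a suitable choice of $B$.
First we note that $Z(\alpha)\gg P$ when $P\le B$. Indeed, for integers $q'\ge1$ and $a'$ put $Z'=\max\{q',h^d|q'\alpha-a'|\}$.
If $a'/q'=a/q$, then $q'\ge q$ and $Z'\gg P$. Otherwise
$$
1\le q'|q\alpha-a|+q|q'\alpha-a'|\ll PZ'B^{-d},
$$
and again $Z'\gg P$. Comparing~\eqref{eq:S2} and~\eqref{eq:Major} with $B=P^4$, we obtain $S_{a,q}I(\gamma)\ll P^{-\kappa+\eps}$.
The cases $\gamma=0$ and $q=1$ give
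\begin{equation}
\label{eq:Local}
S_{a,q}\ll q^{-\kappa+\eps}\mand I(\gamma)\ll(1+|\gamma|)^{-\kappa+\eps}.
\end{equation}
As $\kappa>2$, both $\fS$ and $\fJ$ converge absolutely.

Now let $B$ be large and $Q=B^{1/10}$. The major arcs consist of the $\alpha=a/q+\gamma B^{-d}$ modulo $1$ with $q\le Q$ and $|\gamma|\le Q$.
They are disjoint and of total measure $O(Q^3B^{-d})$. By~\eqref{eq:Major} and~\eqref{eq:Local} they contribute
$$
\fS\fJ B^{n-d}+O\left(B^{n-d+\eps}Q^{-1/(2k)}+B^{n-d-1}Q^5\right).
$$
For all other $\alpha$ we have $Z(\alpha)>Q$. By~\eqref{eq:S1} and Lemma~\ref{lem:Mean} they contribute $O(B^{n-d+\eps}Q^{-1/(2k)})$.
Since $1/(20k)>1/(20d)$, the asymptotic formula follows.

It remains to check positivity. The function $I$ is integrable, so the image under $F$ of the Lebesgue measure on $\cR$ has a continuous
density, whose value at $0$ is $\fJ$. By the implicit function theorem, a nonsingular zero in the interior of $\cR$ makes this value positive.
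The series $m^n\fS$ is an absolutely convergent Euler product. Its factor at $p$ is the limit, as $l\to\infty$, of $p^l$ times the
proportion of $\vec x\in\vec r+m\Z_p^n$ with $p^l\mid F(\vec x)$. By Hensel's lemma this is positive when
$\vec r+m\Z_p^n$ contains a nonsingular zero. \qed

\section{Proof of Theorem~\ref{thm:Many}}

Again let $k=d-1$ and $\sigma=n/2-1$. A translation of the variables preserves the shape~\eqref{eq:cyc} and the degrees of the $g_i$.
So we may assume that $\fB=[1,h]^n$. By orthogonality and Lemma~\ref{lem:Trace} with $\omega_i(x)=\e(\alpha f_i(x))$,
\begin{equation}
\label{eq:NU}
N_F(\fB)\ll h^{n+\eps}\sum_{i=1}^n\int_0^1U_\sigma(g_i;\alpha)\,d\alpha .
\end{equation}
For $n\ge4d-2$ we have $\sigma\ge2k$, and hence $U_\sigma\le U_{2k}$. By Lemma~\ref{lem:Mean} each integral is $O(h^{-d+\eps})$. \qed

\section{Proof of Theorem~\ref{thm:Few}}

The bound~\eqref{eq:NU} holds for all $n\ge2$. If $n\le d$ is even, then $\sigma$ is an integer in $[0,k/2]$, and by
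Lemma~\ref{lem:Mean} each integral in~\eqref{eq:NU} is $O(h^{-\sigma+\eps})$. If $n$ is odd, then $\sigma\pm1/2$ are integers
in $[0,k/2]$, and the Cauchy inequality gives the same bound. Since $n-\sigma=n/2+1$, the result follows. \qed

\section{Comments}

For $d<n<4d-2$, the H\"older inequality bounds each integral in~\eqref{eq:NU} by $O(h^{-d\sigma/(2k)+\eps})$. Hence
for all $n\ge2$ and all $F$ of the shape considered in Theorem~\ref{thm:Many} we have
$$
N_F(\fB)\ll h^{n-d+\eps}+h^{(3n+2)/4+\eps}.
$$
The proofs of these upper bounds allow $f_1,\ldots,f_n$ to be any functions $\Z\to\Z$.

We do not expect the constant $4$ in Theorems~\ref{thm:Asymp} and~\ref{thm:Many} to be optimal.
The usual heuristic suggests that Lemma~\ref{lem:Small} holds for all $s\le k+1$, which would give Theorem~\ref{thm:Many}
for $n\ge2d+2$. Our argument loses at the steps with $j_t\ge2$, because~\eqref{eq:step} uses only one of the new relations.

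Finally, the method depends on each mixed term being linear in one of two variables. It does not apply to the Fermat
and Dwork hypersurfaces, or to a general nonsingular form.

\end{document}
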